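\documentclass[11pt]{article}

\usepackage[centering,margin=1.2in]{geometry}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[shortlabels]{enumitem}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Der}{\mathrm{Der}}
\DeclareMathOperator{\divi}{div}
\renewcommand{\phi}{\varphi}

\title{\bf The Cremona groups are not universal, even for finitely generated groups of birational maps}
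\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

A great many finitely generated groups act faithfully by birational transformations on projective spaces, provided that we are free to choose the dimension. It is natural to wonder whether every finitely generated group that acts faithfully and birationally on some variety is among them. We show that this is not the case. We give a group with seven generators that acts on the product of an elliptic curve and a plane, and we prove that every complex variety on which it acts faithfully maps onto that curve. The group therefore embeds in no complex Cremona group of any rank. There are solvable examples as well, and no other variety can take over the role of projective space.

\section{Introduction}

For a variety~$Y$, let~$\Bir(Y)$ denote its group of birational transformations, or equivalently the automorphism group of its function field. The Cremona group~$\Cr_n(k)$ is the case of the projective space~$\bbP^n$ over a field~$k$. It contains~$\GL_n(k)$, and its finitely generated subgroups go far beyond the linear ones.

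Cantat asked whether every finitely generated group embeds in some Cremona group. Cornulier~\cite{Cornulier} showed that an unsolvable word problem is an obstruction, proved that all groups~$\Bir(Y)$ are sofic, and stressed that the embedding problem was far from closed. Neither of these restrictions has to do with rationality. The rigidity theorems in~\cite{Cantat, Cantat--Xie} do detect rationality, but only in the least possible dimension, and they give no obstruction once the rank may grow. This leaves the following question open. \emph{Does every finitely generated group of birational transformations, of any complex variety, embed in~$\Cr_n(\bbC)$ for some~$n$?} We have not seen it in print in exactly this form, but it is the part of Cantat's problem that concerns rationality.

The closest earlier result is about groups that are not finitely generated. Zarhin~\cite{Zarhin} showed that~$\Bir(E\times\bbP^1)$ fails the Jordan property if~$E$ is an elliptic curve, while the complex Cremona groups have that property~\cite{PS:2, Birkar}. So the whole group embeds in none of them. This argument needs finite subgroups of unbounded order, and a finitely generated group of birational transformations in characteristic zero never has those~\cite{PS:1, Birkar}.

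We answer the question in the negative. The next statement combines Propositions~\ref{prop:threefold} and~\ref{prop:solvable} with Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:intro}
Let~$E$ be an elliptic curve over~$\bbQ$ with a rational point of infinite order. There are a finitely generated subgroup of~$\Bir(E\times\bbP^2)$ and a finitely generated solvable subgroup of~$\Bir(E\times\bbP^3)$ with the following property: if either of them embeds in~$\Bir(Y)$ for a smooth projective complex variety~$Y$, then~$Y$ maps onto~$E$. In particular, neither embeds in~$\Cr_n(k)$ for any~$n$ and any field~$k$ of characteristic zero.
\end{theorem}

The groups are constructed in Section~\ref{sec:Heisenberg}. They contain a Heisenberg group over a ring of functions on~$E$, and our task is to recover~$E$ from an arbitrary action. In Section~\ref{sec:slow}, we use an inequality of Hu~\cite{Hu} to show that the root elements must act with very slow degree growth. In Section~\ref{sec:shifts}, we deduce that they have powers of the form~$t\mapsto t+1$. This provides vector fields, and in Section~\ref{sec:failure} their first jets produce the map to~$E$. The last section also contains a consequence, Theorem~\ref{thm:no_universal}:

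\begin{theorem}
For every complex variety~$Y$, there is a finitely generated group of birational transformations of a threefold that embeds in none of the groups~$\Bir(Y^m\times\bbP^n)$.
\end{theorem}

From now on,~$Y$ is a connected smooth projective complex variety of dimension~$d$, with function field~$K$. We can assume~$d\geqslant2$, because we may replace~$Y$ by~$Y\times\bbP^2$. A birational map~$g$ acts on~$K$ by~$g\phi=\phi\circ g^{-1}$.

\section{Heisenberg structures}\label{sec:Heisenberg}

We fix an elliptic curve~$E$ over~$\bbQ$, with Weierstrass co-ordinates~$x$ and~$y$, and a point~$P\in E(\bbQ)$ of infinite order. For a function~$r\in\bbQ(E)$, we write~$r^+(Q)=r(Q+P)$. Let~$U\leqslant\bbQ(E)^\times$ be the subgroup generated by~$2$ and all translates of~$x$ and~$y$ by multiples of~$P$. Its additive span is a ring~$R\subset\bbQ(E)$, and~$r\mapsto r^+$ is an automorphism of~$R$.

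An element~$g$ of a finitely generated group is \emph{distorted} if the word length of~$g^n$ is~$o(n)$.

\begin{definition}
A \emph{Heisenberg structure} on a finitely generated group~$G$ consists of an element~$\tau\in G$ and three homomorphisms~$r\mapsto a_r,b_r,c_r$ from the additive group of~$R$ to~$G$ such that, for all~$r,s\in R$:
\begin{enumerate}[(H1)]
\item the element~$c_r$ commutes with~$a_s$ and~$b_s$, and~$a_rb_s=c_{rs}b_sa_r$;
\item we have~$\tau^{-1}c_r\tau=c_{r^+}$;
\item each of~$a_r$, $b_r$, and~$c_r$ is conjugated to its square by a distorted element of~$G$.
\end{enumerate}
\end{definition}

In both of our examples, the distorted elements come from the fact that a dilation becomes a commutator in the presence of a second variable. This identity is used in~\cite[Sec.~3]{Szymik}, and the distortion of Heisenberg centres in Cremona groups is studied in~\cite{CC:2}.

\begin{lemma}\label{lem:dilation}
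If a finitely generated group contains~$\mu(u,v)=(uv,v)$ and~$\nu(u,v)=(u,2v)$, then it contains~$\delta(u,v)=(2u,v)$ as a distorted element.
\end{lemma}

\begin{proof}
We have~$\mu\nu=\delta\nu\mu$, and~$\delta$ commutes with~$\mu$ and~$\nu$. Hence~$\delta^{m^2}=\mu^m\nu^m\mu^{-m}\nu^{-m}$, and the word length of~$\delta^n$ is~$O(\sqrt n)$.
\end{proof}

\begin{proposition}\label{prop:threefold}
Consider the birational transformations of~$E\times\bbP^2$ given by
\begin{gather*}
\tau(Q,u,v)=(Q+P,u,v),\qquad\sigma(Q,u,v)=(Q,v,u),\qquad\mu(Q,u,v)=(Q,uv,v),\\
c_r(Q,u,v)=(Q,u+r(Q),v),\qquad\delta_\alpha(Q,u,v)=(Q,\alpha(Q)u,v).
\end{gather*}
The group~$G=\langle\tau,\sigma,\mu,c_1,\delta_2,\delta_x,\delta_y\rangle$ has a Heisenberg structure in which~$c_1$ has infinite order.
\end{proposition}

\begin{proof}
Since~$\tau^{-1}\delta_\alpha\tau=\delta_{\alpha^+}$, the group contains~$\delta_\alpha$ for all~$\alpha\in U$. Since~$\delta_\alpha c_r\delta_\alpha^{-1}=c_{\alpha r}$, it contains~$c_r$ for all~$r\in R$. Put~$a_r=\mu c_r\mu^{-1}$ and~$b_r=\sigma c_r\sigma$, so that
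\begin{equation}\label{eq:ab}
a_r(Q,u,v)=(Q,u+r(Q)v,v),\qquad b_r(Q,u,v)=(Q,u,v+r(Q)).
\end{equation}
The relations (H1) and (H2) can be read off from these formulas. The element~$\delta_2$ conjugates~$c_r$ to its square, and it is distorted by Lemma~\ref{lem:dilation} with~$\nu=\sigma\delta_2\sigma$. As~$a_r$ and~$b_r$ are conjugate to~$c_r$, we get (H3).
\end{proof}

At the cost of one more variable, we can make the group solvable.

\begin{proposition}\label{prop:solvable}
There is a finitely generated solvable subgroup of~$\Bir(E\times\bbP^3)$ that has a Heisenberg structure in which~$c_1$ has infinite order.
\end{proposition}

\begin{proof}
Use co-ordinates~$(Q,u,v,w)$, and let~$\tau$, $a_r$, $b_r$, and~$c_r$ act as before, fixing~$w$. As generators, we take~$\tau$, $a_1$, $b_1$, the map~$w\mapsto2w$, and the six maps that multiply one of~$u$ and~$v$ by one of~$x$, $y$, and~$w$. By Lemma~\ref{lem:dilation}, the group contains~$u\mapsto2u$ and~$v\mapsto2v$ as distorted elements. It therefore contains the dilations of~$u$ and~$v$ by all elements of~$U$. Conjugation by these gives all~$a_r$ and~$b_r$, and commutators give all~$c_r$. The map~$u\mapsto2u$ conjugates~$a_r$ and~$c_r$ to their squares, and~$v\mapsto2v$ does so for~$b_r$. Finally, the action on~$(Q,w)$ is through an abelian group, and its kernel consists of triangular affine maps over~$\bbC(E)(w)$.
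\end{proof}

\section{Slow growth}\label{sec:slow}

This section shows that condition (H3) forces the degrees of iterates to grow more slowly than any positive power of~$n$. The size~$\|f\|$ of a birational map is defined below; it is essentially the larger of the degrees of~$f$ and~$f^{-1}$.

\begin{theorem}\label{thm:slow}
Let~$f$ and~$g$ be elements of a finitely generated subgroup of~$\Bir(Y)$ such that~$g$ is distorted and~$gfg^{-1}=f^2$. Then~$\log\|f^n\|=o(\log n)$.
\end{theorem}

\subsection{Degrees}

We recall some standard facts, for which see~\cite{Dang}. Fix a very ample divisor~$H$ on~$Y$. For~$g\in\Bir(Y)$, let~$H_g$ be the pull-back of~$H$ along~$g$. It is a nef and big class on any resolution of~$g$, and we compute intersection numbers on common resolutions. Put
\[
\deg_i(g)=(H^{d-i}\cdot H_g^i),\qquad\|g\|=d\cdot\max\{\deg_1(g),\deg_1(g^{-1})\}.
\]
We have~$(H_h^{d-i}\cdot H_g^i)=\deg_i(gh^{-1})$ and~$\deg_0(g)=\deg_d(g)=(H^d)$.

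Write~$A\preceq B$ if~$B-A$ is pseudo-effective. Siu's inequality~\cite[Thm.~2.2.15]{Lazarsfeld} says that~$(B^d)\,A\preceq d\,(A\cdot B^{d-1})\,B$ for nef and big classes~$A$ and~$B$. It gives
\begin{equation}\label{eq:Siu}
\|h\|^{-1}H_g\preceq H_{hg}\preceq\|h\|H_g.
\end{equation}
Hence~$\|hg\|\leqslant\|h\|\|g\|$ and~$\deg_i(g)\leqslant\|g\|^i(H^d)$. The same inequality shows that a different choice of~$H$, or of the birational model~$Y$, changes~$\log\|g\|$ by a bounded amount.

We call~$g$ \emph{subexponential} if~$\log\|g^n\|=o(n)$. Distorted elements are subexponential.

\subsection{Products of commuting maps}

We will use the following result of Hu~\cite[Props.~2.2 and~2.4]{Hu}. Let~$A_0,A_1,B_0,B_1$ be nef and big classes on a normal projective variety of dimension~$d\geqslant2$. Suppose that
\[
\kappa^{-1}A_0\preceq A_1\preceq\kappa A_0\qquad\text{and}\qquad\kappa^{-1}B_0\preceq B_1\preceq\kappa B_0
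\]
for some~$\kappa\geqslant1$. Put~$A_s=(1-s)A_0+sA_1$, $B_t=(1-t)B_0+tB_1$, and~$\Phi_i(s,t)=(A_s^{d-i}\cdot B_t^i)$. Then, for~$0<i<d$, we have
\begin{equation}\label{eq:Hu}
|\partial_s\partial_t\log\Phi_i|\leqslant2i(d-i)\kappa^4\,\frac{\sqrt{\Phi_{i-1}\Phi_{i+1}}}{\Phi_i}
\end{equation}
on the unit square.

Hu combines~\eqref{eq:Hu} with a maximum principle to bound the degrees of the iterates of one map. We need a version for several commuting maps, in which the exponents do not depend on how many maps there are.

\begin{proposition}\label{prop:commuting}
Let~$g_1,\dots,g_r\in\Bir(Y)$ be commuting subexponential maps with~$\|g_j\|\leqslant\kappa$ for all~$j$, and put~$M=d^2\kappa^{2d+4}$. Then
\[
\deg_1(g_1\cdots g_r)\leqslant(H^d)\,\bigl(M(r+1)^2\bigr)^{d-1}.
\]
\end{proposition}

\begin{proof}
For~$n\in\bbZ^r$, write~$g^n=g_1^{n_1}\cdots g_r^{n_r}$ and~$|n|=\sum_j|n_j|$, and put
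\[
u_i(n)=\log\frac{\deg_i(g^n)}{(H^d)},
\]
so that~$u_0=u_d=0$. For a function~$u$ on~$\bbZ^r$, let~$\Delta_ju(n)=u(n+e_j)+u(n-e_j)-2u(n)$.

We apply~\eqref{eq:Hu} to~$A_0=H$, $A_1=H_{g_j}$, $B_0=H_{g^n}$, and~$B_1=H_{g_jg^n}$, which is allowed by~\eqref{eq:Siu}. Since the maps commute, the function~$\Phi_i$ takes the value~$\deg_i(g^n)$ at~$(0,0)$ and~$(1,1)$, and the values~$\deg_i(g^{n\pm e_j})$ at the other two corners. Throughout the square, each~$\Phi_l$ is within a factor~$\kappa^d$ of~$\deg_l(g^n)$. Integration over the square therefore gives
\begin{equation}\label{eq:Laplace}
|\Delta_ju_i(n)|\leqslant M\exp\Bigl(\frac{u_{i-1}(n)+u_{i+1}(n)}{2}-u_i(n)\Bigr).
\end{equation}

Put~$w_i=i(d-i)$ and~$\Psi(n)=\max_{0<i<d}u_i(n)/w_i$. Fix~$n$, and let~$i$ attain the maximum. Then~$u_{i\pm1}(n)\leqslant w_{i\pm1}\Psi(n)$. Because~$w_{i-1}+w_{i+1}-2w_i=-2$, the argument of the exponential in~\eqref{eq:Laplace} is at most~$-\Psi(n)$. It follows that
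\begin{equation}\label{eq:Psi}
\Delta_j\Psi(n)\geqslant\Delta_ju_i(n)/w_i\geqslant-Me^{-\Psi(n)}.
\end{equation}

We have~$\Psi(0)=0$ and~$\Psi(n)\leqslant\log\|g^n\|=o(|n|)$. For every~$\varepsilon>0$, the function
\[
\Psi(n)-2\log(1+|n|)-\varepsilon|n|
\]
thus attains its maximum at some point~$n$. Suppose that this maximum exceeds~$\log M$. Then~$n\not=0$, and we can choose~$j$ with~$n_j\not=0$. With~$t=|n|$, the two numbers~$|n\pm e_j|$ are~$t+1$ and~$t-1$. Maximality gives
\[
\Delta_j\Psi(n)\leqslant2\log\frac{t(t+2)}{(t+1)^2}\leqslant-\frac{2}{(t+1)^2}.
\]
But~$Me^{-\Psi(n)}<(t+1)^{-2}$, and this contradicts~\eqref{eq:Psi}.

Letting~$\varepsilon$ tend to zero, we get~$\Psi(n)\leqslant\log M+2\log(1+|n|)$ for all~$n$. The proposition is the case~$n=(1,\dots,1)$, since~$u_1\leqslant(d-1)\Psi$.
\end{proof}

\subsection{A proof of Theorem~\ref{thm:slow}}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
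Put~$\kappa_m=\max_{0\leqslant j\leqslant m}\|f^{2^j}\|$. From~$f^{2^j}=g^jfg^{-j}$, we get~$\log\kappa_m=o(m)$. By submultiplicativity, the map~$f$ and its powers are then subexponential. If~$2^m\leqslant n<2^{m+1}$, the binary expansion of~$n$ writes~$f^{\pm n}$ as a product of at most~$m+1$ of the maps~$f^{\pm2^j}$ with~$j\leqslant m$. Proposition~\ref{prop:commuting} gives~$\log\|f^n\|=O(\log\kappa_m+\log m)=o(m)$.
\end{proof}

\section{Shifts}\label{sec:shifts}

We now turn slow growth into a normal form. Let us call an automorphism~$f$ of~$K$ a \emph{shift} if it is the identity, or if~$K=F(t)$ for a subfield~$F$ that is fixed by~$f$ and an element~$t$ with~$ft=t+1$.

\begin{theorem}\label{thm:shift}
Under the hypotheses of Theorem~\ref{thm:slow}, some positive power of~$f$ is a shift.
\end{theorem}

For the plane, maps that are conjugate to their powers were studied by Blanc and D\'eserti~\cite{Blanc--Deserti}. Our proof uses the action on divisorial valuations, as in~\cite{CC:1, Lonjou--Urech}, and then a dimension count that goes back to Urech's work on polynomial maps~\cite{Urech}.

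The hypotheses pass to the positive powers of~$f$, and we will replace~$f$ by such powers without further notice. Let~$F\subset K$ be the field of elements with a finite orbit under~$f$. It is finitely generated over~$\bbC$, algebraically closed in~$K$, and preserved by~$g$. We can assume that~$f$ fixes it, so that~$F$ is the fixed field of every positive power of~$f$.

\subsection{Eigenvalues and the Albanese variety}

The ring~$K'=K\otimes_F\overline F$ is a field, and~$f$ acts on it~$\overline F$--linearly. The fixed field of each positive power of~$f$ is~$\overline F$.

\begin{lemma}\label{lem:eigen}
If~$fz=\lambda z$ for some non-zero~$z\in K'$ and some~$\lambda\in\overline F$, then~$\lambda=1$.
\end{lemma}

\begin{proof}
The eigenvalues form a subgroup~$\Gamma\leqslant\overline F{}^\times$. By what we have just said about fixed fields, it is torsion-free, and the eigenspaces are lines. They span a~$\Gamma$--graded subring of~$K'$. Its fraction field is finitely generated over~$\overline F$, so it is already generated by the eigenspaces for a finitely generated subgroup~$\Gamma_0$. The subring is free of rank~$[\Gamma:\Gamma_0]$ over its~$\Gamma_0$--part, and so~$\Gamma=\Gamma_0$.

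If~$f^2z=\lambda^2z$ with~$z\not=0$, then one of~$fz\pm\lambda z$ is an eigenvector of~$f$ for the eigenvalue~$\pm\lambda$. The eigenvalues of~$f^2$ are therefore the squares of the elements of~$\Gamma$. If we extend~$g$ to~$K'$, the relation~$gfg^{-1}=f^2$ now gives~$g(\Gamma)=\Gamma^2$. In particular, $g$ maps the finite extension~$F_1=F(\Gamma)$ of~$F$ into itself, and onto itself for degree reasons.

The group~$F_1^\times/\bbC^\times$ is free abelian, as it is a group of divisors. The image of~$\Gamma$ in it has finite index in its saturation. The automorphism~$g$ preserves this saturation and this index, so the image of~$\Gamma$ equals that of~$\Gamma^2$, and it must be trivial. Thus~$\Gamma\leqslant\bbC^\times$, where~$g$ acts trivially. We get~$\Gamma=\Gamma^2$, and a finitely generated torsion-free abelian group with this property is trivial.
\end{proof}

\begin{lemma}\label{lem:Albanese}
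A positive power of~$f$ acts trivially on the Albanese variety~$A$ of~$Y$.
\end{lemma}

\begin{proof}
The group~$\Bir(Y)$ acts on~$A$ by affine maps, whose linear parts lie in~$\GL_m(\bbZ)$ for~$m=2\dim A$. The linear part of~$f$ is conjugate to its square, so it has odd order modulo every power of~$2$. The kernel of~$\GL_m(\bbZ/2^l)\to\GL_m(\bbZ/2)$ is a~$2$--group, so this order does not depend on~$l$. We can therefore assume that~$f$ acts as the translation by a point~$p$. If~$L$ is the linear part of~$g$, then~$Lp=2p$. The eigenvalues of~$L$ are algebraic units, so~$L-2$ is an isogeny, and~$p$ is torsion.
\end{proof}

\subsection{An invariant set of divisors}

We identify prime divisors with the valuations of~$K$ that they define. The degree of a divisor~$D$ on~$Y$ is~$(D\cdot H^{d-1})$.

\begin{lemma}\label{lem:divisors}
After a change of the smooth projective model~$Y$, there is an~$f$--invariant set~$\calB$ of valuations that consists of all prime divisors of~$Y$ except for finitely many, say~$B_1,\dots,B_s$.
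\end{lemma}

\begin{proof}
First, a birational map~$h$ contracts~$O(\|h\|)$ prime divisors. To see this, take a resolution~$p,q\colon Z\to Y$ with~$q=hp$. The effective divisor~$p_*(K_Z-q^*K_Y)$ contains all of them. If~$cH+K_Y$ is ample, its degree is at most~$(K_Y\cdot H^{d-1})+c\deg_1(h)$.

Let~$\calA$ be the set of prime divisors of~$Y$. By Theorem~\ref{thm:slow}, the symmetric difference of~$\calA$ and~$f^n\calA$ is finite and has~$o(n)$ elements. So only finitely many orbits of~$f$ meet both~$\calA$ and its complement. On each infinite one among them, the indicator function of~$\calA$ is constant near either end. The two constants agree, since otherwise that orbit alone would contribute at least~$n$ elements to the symmetric difference.

Hence there is an invariant set~$\calB$ of divisorial valuations that differs from~$\calA$ in finitely many elements. It remains to pass to a smooth projective model over~$Y$ on which the finitely many elements of~$\calB\setminus\calA$ appear as divisors.
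\end{proof}

We fix such a model, and we write~$D_\calB$ for the part of a divisor~$D$ that is supported on~$\calB$. The map~$f$ acts on the free abelian group~$\Div_\calB$ with basis~$\calB$, and~$\divi_\calB\colon K^\times\to\Div_\calB$ is equivariant.

If~$D$ is a prime divisor and~$cH-D$ is effective, then the strict transform of~$D$ under a birational map~$h$ has degree at most~$c\|h\|$. Also, effective divisors of degree at most~$\delta$ have classes of norm~$O(\delta)$ in the N\'eron--Severi group. For each fixed~$D\in\Div_\calB$, we thus have
\begin{equation}\label{eq:class}
\text{the class of~$f^nD$ in~$\NS(Y)$ has norm~$O(\|f^n\|)$.}
\end{equation}

We will twice use the following fact: an automorphism of a finitely generated abelian group whose~$n$th powers have norm~$o(n)$ is of finite order. Indeed, its eigenvalues are roots of unity by Kronecker's theorem, and it has no non-trivial Jordan blocks.

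\begin{lemma}\label{lem:units}
If~$z\in K^\times$ and the divisor~$\divi_\calB z$ is~$f$--invariant, then~$z\in F$.
\end{lemma}

\begin{proof}
Consider first the functions~$u$ with~$\divi_\calB u=0$. Modulo~$\bbC^\times$, they form a lattice in the span of the~$B_i$, and~$f$ acts on it. The zeros and poles of~$f^nu$ have degree~$O(\|f^n\|)=o(n)$, so this action has finite order. Hence~$u$ is an eigenvector of a power of~$f$, and~$u\in F$ by Lemma~\ref{lem:eigen} for that power. For~$z$ as in the statement, this applies to~$u=fz/z$. Then~$fz=uz$ with~$u\in F$, and Lemma~\ref{lem:eigen} gives~$fz=z$.
\end{proof}

\subsection{A proof of Theorem~\ref{thm:shift}}

\begin{proof}[Proof of Theorem~\ref{thm:shift}]
By Lemma~\ref{lem:Albanese}, we can assume that the Albanese map~$Y\to A$ is~$f$--invariant. Call a divisor on~$Y$ \emph{vertical} if it is the pull-back of a divisor on~$A$ whose support does not contain the image of~$Y$. The~$\calB$--part of a vertical divisor is~$f$--invariant.

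Fix a vertical divisor~$T$ that comes from three times an ample class on~$A$. All line bundles on~$A$ that are algebraically equivalent to that class are very ample, and~$\mathrm{Pic}^0(Y)$ is pulled back from~$A$. So every algebraically trivial divisor on~$Y$ is linearly equivalent to~$T-T'$ for an effective vertical divisor~$T'$.

It follows that~$f$ preserves the~$\calB$--parts of the algebraically trivial divisors, and therefore acts on~$\NS(Y)/\langle B_1,\dots,B_s\rangle$. This action has finite order by~\eqref{eq:class}, and we can assume that it is trivial. Then
\[
fH_\calB=H_\calB+\divi_\calB\phi+Z
\]
for some~$\phi\in K^\times$ and some~$f$--invariant~$Z\in\Div_\calB$. We define an injective~$F$--linear map~$\Theta\colon K\to K$ by~$\Theta z=\phi\cdot fz$.

Let~$w\in\mathrm{H}^0(Y,H)\subset K$ be non-zero. We claim that the elements~$\Theta^nw$ for~$n\geqslant0$ span a finite-dimensional vector space over~$F$. By induction on~$n$, the effective divisor~$D_n=f^n(\divi_\calB w+H_\calB)$ satisfies
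\begin{equation}\label{eq:Dn}
D_n=\divi_\calB(\Theta^nw)+H_\calB+nZ.
\end{equation}
The class of~$D_n-H$ lies in the span of the~$B_i$. By~\eqref{eq:class}, we can write it as~$\sum_im_i(n)B_i$ with integers~$m_i(n)=O(\|f^n\|)$. There are therefore a function~$\psi_n$ and an effective vertical divisor~$T_n$ such that
\begin{equation}\label{eq:psi}
\divi\psi_n=D_n+T_n-H-T-\sum_im_i(n)B_i.
\end{equation}
Comparing~\eqref{eq:Dn} with~\eqref{eq:psi}, we see that~$\divi_\calB(\Theta^nw/\psi_n)$ is~$f$--invariant. By Lemma~\ref{lem:units}, the functions~$\Theta^nw$ and~$\psi_n$ agree up to a factor in~$F^\times$.

Let~$\delta_N$ be the maximum of~$1$ and the numbers~$|m_i(n)|$ for~$n\leqslant N$. By Theorem~\ref{thm:slow}, we have~$\delta_N=N^{o(1)}$. The functions~$\psi_0,\dots,\psi_N$ all lie in
\[
\mathrm{H}^0\Bigl(Y,\,H+T+\delta_N\sum_iB_i\Bigr),
\]
and this space has dimension~$O(\delta_N^d)=N^{o(1)}$. They are thus linearly dependent for large~$N$. This gives a linear relation over~$F$ among the~$\Theta^nw$, and the claim follows.

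So~$\mathrm{H}^0(Y,H)$ lies in a finite-dimensional~$F$--subspace~$V\subset K$ that is stable under~$\Theta$. The ratio of two eigenvectors of~$\Theta$ in~$V\otimes_F\overline F\subset K'$ is an eigenvector of~$f$. By Lemma~\ref{lem:eigen}, there is only one eigenvalue, and it lies in~$F$ because the trace does. Choose an eigenvector~$v_0\in V$. Then~$f$ acts unipotently on the space~$v_0^{-1}V$, and this space generates the field~$K$ because~$H$ is very ample.

If~$K=F$, then~$f$ is the identity. Otherwise, the space~$v_0^{-1}V$ contains an element~$t$ with~$ft-t\in F^\times$, and we can scale it so that~$ft=t+1$. The operator~$f-1$ is surjective on~$F[t]$, and its kernel on~$K$ is~$F$. By induction, every element killed by a power of~$f-1$ lies in~$F[t]$. Therefore~$K=F(t)$.
\end{proof}

\section{Failure of universality}\label{sec:failure}

We can now recover the elliptic curve from an action.

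\begin{theorem}\label{thm:main}
Let~$G$ be a finitely generated group with a Heisenberg structure, and let~$\rho\colon G\to\Bir(Y)$ be a homomorphism such that~$\rho(c_1)$ has infinite order. Then there are a surjective morphism~$\pi\colon Y\to E$ and an integer~$n\geqslant1$ with~$\pi\circ\rho(\tau)=\pi+nP$.
\end{theorem}

The idea of reconstructing a ring from commutator relations is familiar from the theory of abstract homomorphisms of linear groups~\cite{Borel--Tits, Rapinchuk}. There, finite dimensionality comes from the representation. Here, it will come from the first jets of vector fields.

\subsection{Logarithms}

For a shift~$f$ with~$K=F(t)$, let~$\partial_f$ be the~$F$--derivation~$\partial/\partial t$, and let~$\partial_f=0$ for the identity. This depends only on~$f$, and we have~$\partial_{f^e}=e\partial_f$. For any automorphism~$f$ such that~$f^e$ is a shift for some~$e\geqslant1$, we can thus define
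\[
\log f=\frac1e\,\partial_{f^e}\in\Der_\bbC(K).
\]
The logarithm is compatible with conjugation, and it vanishes only if~$f$ has finite order.

\begin{lemma}\label{lem:log}
Suppose that each of~$a,b,c\in\Bir(Y)$ has a positive power that is a shift.
\begin{enumerate}[\upshape(a)]
\item If~$c=ab=ba$, then~$\log c=\log a+\log b$.
\item If~$c$ commutes with~$a$ and~$b$, and~$ab=cba$, then~$\log c=[\log a,\log b]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By passing to~$(a^e,b^e,c^e)$ or to~$(a^e,b^e,c^{e^2})$, respectively, we can assume that all three are shifts.

For a shift~$f$ and a polynomial~$p\in\bbZ[S_1,S_2]$ without constant term, let~$f^p$ be the automorphism of~$K(S_1,S_2)$ that fixes~$F(S_1,S_2)$ and sends~$t$ to~$t+p$; for the identity, let it be the identity. It preserves the local ring of~$K[S_1,S_2]$ at the origin, and it acts on the completion as~$\exp(p\,\partial_f)$. For any given~$z\in K(S_1,S_2)$, we have
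\[
(f^pz)(m,n)=f^{p(m,n)}\bigl(z(m,n)\bigr)
\]
for all~$(m,n)\in\bbZ^2$ outside a proper Zariski closed subset.

The identities~$a^mb^m=c^m$ in case (a) and~$a^mb^n=c^{mn}b^na^m$ in case (b) therefore imply
\[
a^{S_1}b^{S_1}=c^{S_1}\qquad\text{and}\qquad a^{S_1}b^{S_2}=c^{S_1S_2}b^{S_2}a^{S_1},
\]
respectively. Now compare the coefficients of~$S_1$ in the first equation and those of~$S_1S_2$ in the second.
\end{proof}

\subsection{A proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By (H3) and Theorem~\ref{thm:shift}, the derivations
\[
\xi_r=\log\rho(a_r),\qquad\eta_r=\log\rho(b_r),\qquad\zeta_r=\log\rho(c_r)
\]
are defined for all~$r\in R$, and~$\zeta_1\not=0$. Let~$\theta$ be the automorphism~$\phi\mapsto\phi\circ\rho(\tau)$ of~$K$. By Lemma~\ref{lem:log}, the derivations are additive in~$r$, and (H1) and (H2) give
\begin{equation}\label{eq:bracket}
[\xi_r,\eta_s]=\zeta_{rs},\qquad\theta\zeta_r\theta^{-1}=\zeta_{r^+}.
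\end{equation}

Put~$R_K=R\otimes_\bbZ K$, and define a~$K$--linear map~$\zeta\colon R_K\to\Der_\bbC(K)$ by~$\zeta(r\otimes\phi)=\phi\zeta_r$. Let
\[
I=\{w\in R_K\mid\zeta(wR_K)=0\}
\]
be the largest ideal in its kernel. It is proper because~$\zeta_1\not=0$. By the second equation in~\eqref{eq:bracket}, it is invariant under the ring automorphism~$\vartheta(r\otimes\phi)=r^+\otimes\theta\phi$.

We claim that~$I$ has finite codimension over~$K$. Choose a transcendence basis of~$K$, with partial derivatives~$\partial_1,\dots,\partial_d$. The first jet of a derivation~$\xi=\sum_l\xi^l\partial_l$ is the vector~$j(\xi)=(\xi^l,\partial_m\xi^l)_{l,m}\in K^{d+d^2}$. For fixed~$\eta$, the formula
\[
[\xi,\eta]^l=\sum_m\bigl(\xi^m\partial_m\eta^l-\eta^m\partial_m\xi^l\bigr)
\]
expresses the bracket as a~$K$--linear function of~$j(\xi)$. Suppose that~$w=\sum_ir_i\otimes\phi_i$ satisfies~$\sum_i\phi_i\,j(\xi_{r_i})=0$. Then
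\[
\zeta(ws)=\sum_i\phi_i\,[\xi_{r_i},\eta_s]=0
\]
for all~$s\in R$, and so~$w\in I$. Thus~$I$ contains the kernel of a~$K$--linear map~$R_K\to K^{d+d^2}$, and the claim follows.

Consequently, the set of~$K$--algebra homomorphisms~$\chi\colon R_K/I\to\overline K$ is finite and not empty. Let~$n$ be its size. Each~$\chi$ defines a point~$Q_\chi=(\chi(x),\chi(y))$ in~$E(\overline K)$. The sum~$\pi=\sum_\chi Q_\chi$ is Galois invariant, so it lies in~$E(K)$.

The two morphisms~$\mathrm{Spec}(R\otimes\bbQ)\to E$ given by~$(x,y)$ and~$(x^+,y^+)$ differ by~$P$ at the generic point, and hence everywhere. This shows that
\[
(\chi(x^+),\chi(y^+))=Q_\chi+P.
\]
Extend~$\theta$ to~$\overline K$. The rule~$\chi\mapsto\chi'=\theta^{-1}\chi\vartheta$ permutes our set of homomorphisms, and the last equation reads~$\theta(Q_{\chi'})=Q_\chi+P$. Summation over~$\chi$ gives~$\theta(\pi)=\pi+nP$.

As~$P$ has infinite order, the point~$\pi$ is not fixed by~$\theta$, so it does not lie in~$E(\bbC)$. It is therefore a non-constant rational map from~$Y$ to~$E$. Since~$Y$ is smooth and projective, this map is a surjective morphism.
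\end{proof}

Theorem~\ref{thm:intro} follows. Projective space does not map onto an elliptic curve, and a finitely generated subgroup of~$\Cr_n(k)$ is defined over a finitely generated subfield of~$k$, which embeds in~$\bbC$ if the characteristic is zero.

\subsection{Other varieties}

Replacing projective space by a different variety does not restore universality.

\begin{theorem}\label{thm:no_universal}
For every complex variety~$Y$, there are an elliptic curve~$E$ and a finitely generated subgroup of~$\Bir(E\times\bbP^2)$ that embeds in none of the groups~$\Bir(Y^m\times\bbP^n)$.
\end{theorem}

\begin{proof}
We can assume that~$Y$ is smooth and projective. If~$Y^m\times\bbP^n$ maps onto~$E$, then~$E$ is an isogeny factor of the Albanese variety of~$Y$, and there are only finitely many of those. By Theorem~\ref{thm:intro}, it suffices to find infinitely many complex isogeny classes that contain a curve over~$\bbQ$ with a rational point of infinite order.

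For odd~$l\geqslant1$, consider the curve~$y^2=x^3+lx+1$ with the point~$P=(0,1)$. The~$x$--co-ordinate of~$2P$ is~$l^2/4$, so~$P$ has infinite order by the Nagell--Lutz theorem. The~$j$--invariant is not integral at any prime~$p\geqslant5$ that divides~$4l^3+27$. Infinitely many primes occur in this way as~$l$ varies, and the finite set of primes at which the~$j$--invariant is not integral is an isogeny invariant.
\end{proof}

Our results leave three cases open. We have not treated Cremona groups in positive characteristic. We do not know whether there is an example on the surface~$E\times\bbP^1$, where Lemma~\ref{lem:dilation} is not available. And since our obstruction lives on the Albanese variety, it does not decide whether every finitely generated group of birational transformations of a rationally connected variety embeds in a Cremona group.

\end{document}
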